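# The homotopy groups of the K(2)-local sphere and its exotic twists at the prime 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Henn, Karamanov and Mahowald computed the Adams–Novikov spectral sequence of the $K(2)$-local mod 3 Moore spectrum. We carry out the integral calculation. We determine $H^*(\mathbb G_2,E_*)$ and then every homotopy group of $L_{K(2)}S^0$ and of the eight exotic invertible spectra, with all additive extensions resolved. The homotopy groups of their reductions modulo any power of 3 follow.

## 1. Introduction

Throughout, the prime is 3, $E$ is Morava $E$-theory of height 2, and $G=\mathbb G_2$ is the extended stabilizer group.

### Previous results

- The mod 3 Moore spectrum was treated by Shimomura [Sh], and more precisely by Henn–Karamanov–Mahowald [HKM].
- Shimomura–Wang [SW] published a calculation for the sphere. Goerss–Henn–Mahowald [GHM] later computed $H^*(G,E_0)$ and proved that $\pi_{-3}$ and $\pi_{-4}$ have rank one. As they point out, this contradicts [SW]. I know of no corrected integral calculation.
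- The groups $H^s(G,E_*)$ for $s\le2$ are essentially due to Miller–Ravenel–Wilson [MRW]. For the cohomology in high degrees, compare Symonds [Sy].
- Goerss–Henn–Mahowald–Rezk [GHMR2] proved that the exotic Picard group is $(\mathbb Z/3)^2$. Ichigi–Shimomura [IS1, IS2] studied one exotic $E(2)$-local sphere and some exotic Moore spectra, before [GHM] and [GHMR2]. Goerss–Henn [GH] studied exotic twists of $V(1)$.
- At primes $p\ge5$ the sphere is known by Shimomura–Yabe and Behrens [SY, B2]; see also [PV] for the mod $p$ calculation. Degreewise finite generation at all heights is announced in [O].

### Notation

Let $v$ be the 3-adic valuation. For $x\ne0$, put $\ell(x)=v(x)$ if $x/3^{v(x)}\equiv1 \pmod 3$, and $\ell(x)=v(x)+1$ otherwise. Put $\ell(0)=\infty$ and
$$\rho(k)=\begin{cases}\ell(k)+2,&k\text{ even},\\ \ell(1+k/3^{v(k)}),&k\text{ odd}.\end{cases}$$

Given $m$, we always write $r=v(m)+1$. Define three groups.

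- $A_m=\mathbb Z/3^r$ for $m>0$, and $A_m=0$ for $m<0$.
- $B_m=\bigoplus_s\mathbb Z/3^{\lambda(s)}$, summed over $s\neq0$ with $i:=4s-m\ge1$. Here $\lambda(s)$ counts the integers $\mu$ with $0\le\mu\le\min(v(s),v(i))$ and $i\le \mathsf a(v(s)-\mu)$, where $\mathsf a(0)=1$ and $\mathsf a(n)=4\cdot3^{n-1}-1$ for $n\ge1$.
- $Y_m=\bigoplus_k\mathbb Z/3^{\min(\rho(k),r)}$, summed over even $k$ with $0\le m-6k<2$ and odd $k$ with $0\le m-6k<4\cdot3^{v(k)}$. We read $Y_0$ as $\mathbb Z_3$.

### Results

**Theorem A.** For $m\ne0$, the groups $H^s=H^s(G,E_{4m})$ are as follows.

1. $H^0=0$, $H^1\cong A_m$ and $H^2\cong A_m\oplus B_m$.
2. $H^3$ is $B_m\oplus Y_m$, with one summand $\mathbb Z/3$ removed if $m\equiv1 \pmod 6$ and one added if $m\equiv4\pmod 6$.
3. $H^4$ is $Y_m$, with one summand $\mathbb Z/3$ added if $m\equiv0,4\pmod6$.
4. In degrees $s\ge5$, $H^s(G,E_*)$ agrees with
$$\widehat H=\mathbb F_3[\Delta^{\pm1},\beta^{\pm1}]\otimes\Lambda(\alpha,e,\zeta).$$
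The generators have bidegrees $(0,24)$, $(2,12)$, $(1,4)$, $(3,0)$, $(1,0)$, in the order listed.

We normalize $\Delta=\pm\beta_{3/3}/\beta_1$. Put $\varepsilon=\Delta\beta^{-2}e\zeta$ and $\nu=\Delta^{-1}d_5\Delta$. Then $H^5(G,E_4)$ has basis $\nu,\varepsilon\nu$.

By [GHMR2], the $K(2)$-local spectra with Morava module $E_*$ are nine spectra $X_{a,b}$, with $a,b\in\mathbb Z/3$. They are characterized by the differential
$$d_5\iota=(-a+b\varepsilon)\nu\iota$$
on a generator $\iota$ of $H^0$. In particular $X_{0,0}=L_{K(2)}S^0$.

Let $\mathcal K$ consist of $0$, the odd integers, and the integers $2\cdot3^nt$ with $t\equiv2,5\pmod 9$.

**Theorem B.** Write $n=4m-s=24k+i$ with $1\le s\le4$ and $-4\le i\le19$. Let $j=k-a \bmod 3$. If $n\notin\{-2,-1,0,2,3\}$, then $\pi_nX_{a,b}$ is obtained from
$$A_m\ \ (s=1),\qquad A_m\oplus B_m\ \ (s=2),\qquad B_m\oplus Y_m\ \ (s=3),\qquad Y_m\ \ (s=4)$$
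by the following modification.

| $i$ | condition | I: $j=0,b=0$ | II: $j=0,b\ne0$ | III: $j=1$ | IV: $j=2$ |
|---|---|---|---|---|---|
| −4 | | ↓ | ↓ | ↓, +1 if $b=0$; ↑ if $b\neq0$ | 0 |
| −3 | | ↓ | ↓ | ↓ | 0 |
| −2, 6, 16 | | 0 | 0 | +1 | +1 |
| −1 | | +1 | +1 | +1 | +2 |
| 0 | | 0 | 0 | −1 | 0 |
| 1 | $k\in\mathcal K$ | −1 | −1 | −1 | −1 |
| 1 | $k\notin\mathcal K$ | −1 | −1 | −1 | 0 |
| 2 | $k\in\mathcal K$ | +1 | 3→9 | 0 | 0 |
| 2 | $k\notin\mathcal K$ | +1 | +1 | 0 | +1 |
| 3, 19 | | +1 | +1 | 0 | 0 |
| 5, 15 | | 0 | 0 | +1 | 0 |
| 7, 17 | | 0 | 0 | 0 | +1 |
| 9, 10 | $k\not\equiv5\ (6)$ | +1 | 0 | −1 | 0 |
| 9 | $k\equiv5,11\ (18)$ | +1 | 0 | 9→3 | 9→3, +1 |
| 9 | $k\equiv17\ (18)$ | +1 | 9→27 | 0 | +1 |
| 10 | $k\equiv5,11\ (18)$ | +1 | 9→3, +1 | 9→3 | 9→3, +1 |
| 10 | $k\equiv17\ (18)$ | +1 | +1 | 0 | +1 |
| 12, 13 | $k\not\equiv3\ (6)$ | +2 | +1 | +1 | 0 |
| 12 | $k\equiv3\ (6)$ | +1 | +1 | +1 | 0 |
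| 13 | $k\equiv3\ (6)$ | +1 | 3→9 | +1 | 0 |
| 4, 8, 11, 14, 18 | | 0 | 0 | 0 | 0 |

An entry $\pm t$ adds or removes $t$ summands $\mathbb Z/3$. An entry $x\to y$ replaces a summand $\mathbb Z/x$ by $\mathbb Z/y$. The symbols ↓ and ↑ replace the summand of $Y_{6k}$ indexed by $k$ with $\mathbb Z/3^{\min(\rho(k)-1,r)}$ and $\mathbb Z/3^{\min(\rho(k),r+1)}$ respectively. They leave $Y_0=\mathbb Z_3$ unchanged.

The remaining groups are:

| $n$ | I | II | III | IV |
|---|---|---|---|---|
| −2 | 0 | 0 | 0 | 0 |
| −1 | $\mathbb Z_3\oplus\mathbb Z/3$ | $\mathbb Z_3$ | $\mathbb Z_3$ | $\mathbb Z_3\oplus\mathbb Z/3$ |
| 0 | $\mathbb Z_3\oplus\mathbb Z/3$ | $\mathbb Z_3\oplus\mathbb Z/3$ | $\mathbb Z_3$ | $\mathbb Z_3\oplus\mathbb Z/3$ |
| 2, 3 | $(\mathbb Z/3)^2$ | $\mathbb Z/3$ | $\mathbb Z/3$ | 0 |

At odd primes the universal coefficient sequence splits [AT], which gives the following.

**Corollary C.** For every $l\ge1$, the group $\pi_n(X_{a,b}/3^l)\cong(\pi_nX_{a,b})/3^l\oplus(\pi_{n-1}X_{a,b})[3^l]$ is given explicitly by Theorem B.

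The spectrum treated in [HKM] is the case $l=1$, $a=b=0$. The new results are Theorem A(2),(3) and Theorem B. They describe abelian groups; multiplicative extensions are not addressed. For the sphere they replace the calculation of [SW], which is not used here and with which I have not made a stem-by-stem comparison.

The main step is Section 3. It computes the top cohomology by a residue calculation, without an integral formula for the middle map of the duality resolution. The leading-term method goes back to [MRW], and splitting off the centre follows [B2].

## 2. Results used

Write $G=\Gamma\times(1+3\mathbb Z_3)$ with $\Gamma=\mathbb G_2^1$. The central element $4$ acts on $E_{4m}$ by $4^{-2m}$, and cohomology vanishes in internal degrees not divisible by 4.

For $l\le r$ we regard $H^*(\Gamma,E_{4m}/3^l)$ as a subgroup of $H^*(G,E_{4m}/3^l)$ by inflation, and call its elements *horizontal*. Let $\partial_l$ be the Bockstein from mod $3^l$ to integral $G$-cohomology.

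**(R1) The duality spectral sequence** [GHMR1; HKM, §3]. There is a spectral sequence $\mathcal E_1^{p,q}(M)\Rightarrow H^{p+q}(\Gamma,M)$. Its nonzero terms are
$$\mathcal E_1^{0,*}=\mathcal E_1^{3,*}=H^*(G_{24},M),\qquad \mathcal E_1^{1,0}=\mathcal E_1^{2,0}=M^-:=\{x\in M^{Q_8}:\omega x=-x\}.$$
Here $\omega$ is a primitive eighth root of unity. The first map of the bottom row is $1-\omega$. Up to natural isomorphism, the last is the transfer $\operatorname{Tr}:M^-\to M^{G_{24}}$.

The ring $H^0(G_{24},E_*)$ is the completed ring of modular forms. In positive degrees, $H^*(G_{24},E_*)$ agrees with $\mathbb F_3[\Delta^{\pm1},\beta]\otimes\Lambda(\alpha)$ and is killed by $3,c_4,c_6$.

**(R2) The mod 3 calculation** [HKM, 1.1–1.6]. Take $M=E_*/3$, and write internal degrees as $4m$.

- (a) $\mathcal E_2^{3,0}$ has basis $v_1^{m-6k}\overline\Delta_k$, with $k$ as in the definition of $Y_m$. The differential $d_3$ vanishes.
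- (b) $\mathcal E_2^{2,0}$ has basis $v_1^i\overline b_t$, with $m=2t+i$. Either $t=3^{n+1}(6\mu+1)$ and $0\le i<6\cdot3^n+2$, or $t=3^n(18\mu+11)$ and $0\le i<10\cdot3^n+2$.
- (c) $H^0(\Gamma,M)=\mathbb F_3[v_1]$ and $v_1^2\beta=0$. Also $v_1^{-1}H^*(\Gamma,M)=\mathbb F_3[v_1^{\pm1}]\{1,\alpha'\}$, where $\alpha'=\alpha|_\Gamma$.
- (d) There is a class $\tilde\alpha\in H^1(\Gamma,E_{12}/3)$ with $\partial_1\tilde\alpha=\beta$, and $\alpha\tilde\alpha=-v_1\beta$ on $G_{24}$. The image of $H^1(\Gamma,M)\to H^1(G_{24},M)$ has basis $\Delta^k\alpha$ for $k\in\mathcal K$ and $\Delta^k\tilde\alpha$ for $k\not\equiv5\pmod 6$. Its kernel is killed by $\beta$.
- (e) $H^2(\Gamma,M)$ is generated over $\mathbb F_3[v_1]$ by lifts of all the $\Delta^k\beta$ and by the $\overline b_t$. We have $\beta v_1\overline b_t=0$ and $\beta\overline b_{18\mu+11}=\pm\overline\Delta_{6\mu+4}\alpha$.

**(R3) Bocksteins** [HKM, Lemma 7.1]. Let $x$ be horizontal mod $3^l$. The mod 3 reduction of $\partial_lx$ is the reduction of the $\Gamma$-Bockstein of $x$, plus $\pm3^{-l}(4^{-2m}-1)\zeta x$. In particular $\alpha'=\alpha\pm v_1\zeta$.

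**(R4) Degree zero** [GHM, §§3–4]. The bottom row for $E_0$ has cohomology $\mathbb Z_3,0,0,\mathbb Z_3$. With $e$ generating the last group,
$$H^*(\Gamma,E_0)=\Lambda(e)\otimes\mathbb Z_3[\beta^2\Delta^{-1}]/(3\beta^2\Delta^{-1}),\qquad H^*(G,E_0)=H^*(\Gamma,E_0)\otimes\Lambda(\zeta).$$

**(R5) The beta family** [MRW, Theorem 6.1]. In degree $4m$, the group $H^0(G,E_*/(3^\infty,v_1^\infty))$ is $B_m$, plus a summand generated by $v_1^m/3^r$ when $m<0$. The generators of $B_m$ are $x(s)/(3^{\lambda(s)}v_1^{4s-m})$, where $x(s)\equiv v_2^s \bmod (3,v_1)$ depends only on $s$.

**(R6) The complex $V(1)$** [GH, §3.2]. The ring $H^*(\Gamma,E_*/(3,v_1))$ embeds in $\mathbb F_3[w^{\pm1},\beta]\otimes\Lambda(\alpha,a_{35})$, with $|w|=(0,8)$ and $|a_{35}|=(1,36)$. Its first cohomology group is spanned by the $w^i\alpha$ and injects into that of $G_{24}$.

**(R7) Differentials.** The classes $\alpha,\beta,\zeta$ are permanent cycles for the sphere, and $\tilde\alpha$ is one for $S/3$. For $E^{hG_{24}}$ we have $d_5\Delta=\pm\alpha\beta^2$ and $d_9(\alpha\Delta^2)=\pm\beta^5$ [GHMR1]. For $L_{K(2)}S/3$ we have $d_5(\overline\Delta_2\beta^2)=0$ [HKM, Lemma 8.1]. The spectral sequence of each $X_{a,b}$ converges, with a horizontal vanishing line [GHMR2, §4].

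## 3. The cokernel of the transfer

In this section $3\mid m$. Put
$$N_m=\mathcal E_2^{3,0}(E_{4m})=E_{4m}^{G_{24}}/\operatorname{Tr}(E_{4m}^-).$$
This is a finitely generated $\mathbb Z_3$-module by (R2a). For $m=6k$, let $\varphi:N_m\to\mathbb F_3$ be defined by $\beta f=\varphi(f)\beta\Delta^k$ in the cohomology of $G_{24}$.

**Proposition 3.1.** Let $m\ne0$.

1. $N_m/3^r\cong Y_m$.
2. If $m=6k$, then $N_m/3^r=\langle g\rangle\oplus N'$, where $g$ has order $3^{\min(\rho(k),r)}$, $\varphi(g)\neq0$ and $\varphi(N')=0$. Moreover, $\varphi$ is nonzero on $N_m[3^r]$ if and only if $\rho(k)\le r$.
3. $N_{-3}$ is cyclic of order at least 27, possibly infinite.

### 3.1. Coordinates and residues

Since $-1$ acts trivially on $E_{4*}$, we may use the deformation theory of the supersingular curve $y^2=x^3-x$ [B1]. Its automorphism $\mathbf i$ and its Frobenius anticommute and have squares $-1$ and $-3$. So do the elements $\omega^2$ and $\omega S$ used in [HKM]. The two pairs are therefore conjugate, by Skolem–Noether.

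Under this identification, $E_{4*}^{Q_8}$ is the completed ring of modular forms for the curves $y^2=x^3+a_2x^2+a_4x$, and $v_1\equiv\pm a_2 \pmod 3$. The element $\omega=\pm(1\pm\mathbf i)/\sqrt{-2}$ acts by the normalized 2-isogeny
$$a_2\mapsto a_2,\qquad a_4\mapsto a_2^2/4-a_4.$$

Put $z=8a_4/a_2^2-1$. Then $\omega z=-z$, and
$$c_4=2a_2^2(5-3z),\qquad c_6=-4a_2^3(7-9z),\qquad \Delta=\tfrac18a_2^6(1+z)^2(1-z).$$
Define
$$h=(z+1)^2(z-1),\qquad c=1-\tfrac97z,\qquad J=h/c^2,\qquad\theta=(1-\tfrac35z)^2/c.$$
Up to constant units, $J=\Delta/c_6^2$ and $dJ/J=\theta\,dz/(z^2-1)$. With $d=-\lfloor m/2\rfloor$, we have
$$E_{4m}^{Q_8}=a_2^mz^{-d}\,\mathbb Z_3[[1/z]],\qquad E_{4m}^{G_{24}}=c_6^{m/3}J^{\lfloor m/6\rfloor}\,\mathbb Z_3[[1/J]].$$

We work in the 3-adic completion of $\mathbb Z_3((1/z))$, which is free of rank 3 over that of $\mathbb Z_3((1/J))$. The *degree* of a series is its largest exponent. It refers to $z$ unless we say $J$-degree.

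Let $V=\bigoplus_{3\lambda\ge d}\mathbb Z_3J^\lambda$. The Pontryagin dual of $E_{4m}^{G_{24}}$ is $V\otimes\mathbb Q_3/\mathbb Z_3$, where $P$ acts by
$$f\mapsto\operatorname{Res}_J\big(c_6^{-m/3}fP\,dJ/J\big).$$
Residues are compatible with traces. So, up to a constant unit, the composite of this functional with $\operatorname{Tr}$ is
$$a_2^mf(z)\longmapsto\operatorname{Res}_z\Big(f\cdot c^{-m/3}\theta P\,\frac{dz}{z^2-1}\Big).\tag{1}$$

Define
$$\Phi(P)=\text{the sum of the terms of }c^{-m/3}\theta P\text{ of even degree }>d.$$
The functional (1) kills every odd series $f$ of degree $\le-d$ exactly when $\Phi(P)=0$. Therefore
$$N_m^\vee=\ker\big(\Phi\text{ on }V\otimes\mathbb Q_3/\mathbb Z_3\big).\tag{2}$$
If $3\lambda<d$, then $J^\lambda$ gives the zero functional, so $\Phi(J^\lambda)=0$. Such terms may always be discarded.

We will repeatedly use the expansion
$$c^{-m/3}\theta J^\lambda=h^\lambda U,\qquad U\in1+3z\,\mathbb Z_3[[3z]],\qquad U\equiv1-\tfrac65z\pmod 9.\tag{3}$$

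### 3.2. The calculation modulo 3

Put $\delta(\lambda)=3\lambda$ for even $\lambda$, and $\delta(\lambda)=3\lambda-2\cdot3^{v(\lambda)}+1$ for odd $\lambda$. The next lemma adapts the construction of the classes $\Delta_k$ in [HKM].

**Lemma 3.2.** There are monic $f_\lambda\in\mathbb F_3[J^{\pm1}]$ of $J$-degree $\lambda$ whose even part in $z$ has degree $\delta(\lambda)$.

*Proof.* Modulo 3, $J=z^3+z^2-z-1$. If $\lambda$ is even or prime to 3, take $f_\lambda=J^\lambda$.

Now let $\lambda$ be odd, and let the even part of $f_\lambda$ begin with $tz^\delta$, where $\delta=\delta(\lambda)$. Note that $\delta$ is even and prime to 3. The even part of $f_\lambda^3$ is $tz^{3\delta}+O(z^{3\delta-6})$. The even part of $J^\delta$ is
$$z^{3\delta}+\Big(\tbinom\delta2-\delta\Big)z^{3\delta-2}+\cdots=z^{3\delta}-z^{3\delta-2}+\cdots.$$
Since $\delta(3\lambda)=3\delta-2$, we may take $f_{3\lambda}=f_\lambda^3-tJ^\delta$. ∎

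Write an even integer as $1+3^nt$ with $3\nmid t$. It equals $\delta(\lambda)$ for an even $\lambda$ exactly when $n=0$ and $t\equiv2\pmod 3$. It equals $\delta(\lambda)$ for an odd $\lambda$ exactly when $t\equiv1,4\pmod9$. In both cases $\lambda$ is unique, so $\delta$ is injective.

Call $\lambda$ *alive* if $\delta(\lambda)\le d\le3\lambda$. This says precisely that $k=-\lambda$ indexes a summand of $Y_m$. Since $c\equiv\theta\equiv1 \pmod 3$, Lemma 3.2 has two consequences modulo 3:

- The $f_\lambda$ with $\lambda$ alive give a basis of $\ker\Phi$.
- The degree of any nonzero element of $\operatorname{im}\Phi$ is a value of $\delta$.

### 3.3. Chains

Let $\gamma(\lambda)$ be the least even integer greater than $3\lambda$. If $\gamma(\lambda)=\delta(\lambda^+)$ for some $\lambda^+$, call $\lambda^+$ the *successor* of $\lambda$. The description of the values of $\delta$ gives:

- An even $\lambda$ has a successor exactly when $\lambda\not\equiv2\pmod3$. It is $\lambda+1$.
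- An odd $\lambda=3^nt$ with $3\nmid t$ has a successor exactly when $t\equiv1,4\pmod9$. It is $\lambda+2\cdot3^n$.

The *chain* $\kappa_0,\kappa_1,\dots$ of $\kappa$ consists of $\kappa$ and its iterated successors, with $\kappa$ listed twice if it is even. For even $K$ the chain is
$$K,\ K,\ K+1,\ K+3,\ K+9,\ \dots$$
It is infinite if $K=0$. Otherwise, with $N=v(K)$, it has $N+3$ terms if $K/3^N\equiv1\pmod3$, and $N+2$ terms if not.

An odd $\kappa=3^nt$ with $t\equiv2\pmod 3$ has a chain of length one. If $t\equiv1 \pmod 3$, its chain is that of $K=\kappa-3^n$ with the first $n+2$ terms removed. In every case, **the chain of $\kappa$ has length $\rho(-\kappa)$.**

Distinct alive indices have disjoint chains. Indeed, the successor map is injective, and an iterated successor $\lambda$ of an alive $\kappa$ has $\delta(\lambda)>3\kappa\ge d$, so it is not alive.

Let $\kappa$ be alive and $l\le\rho(-\kappa)$. An *$l$-solution of type $\kappa$* is an element $P\in V$ such that:

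- $\Phi(P)\equiv0 \pmod{3^l}$;
- $P\bmod3^{i+1}$ has $J$-degree $\kappa_i$ for each $i<l$.

We always delete the terms above $J^{\kappa_{l-1}}$, which are divisible by $3^l$. Put $\operatorname{ob}(P)=3^{-l}\Phi(P)\bmod3$.

**Lemma 3.3.** Assume $l\ge2$ if $\kappa$ is even. Then $\operatorname{ob}(P)$ has degree $\gamma(\kappa_{l-1})$.

*Proof.* Let $\lambda=\kappa_{l-1}$. If $\lambda$ is even, then $l=2$, $m=-6\lambda$, and $P$ is a unit multiple of $J^\lambda$. The claim follows from
$$c^{-m/3}\theta J^\lambda\equiv h^\lambda\big(1+\tfrac3{35}z+\tfrac9{25}z^2\big)\pmod{27}.$$

Let $\lambda$ be odd, and work modulo $3^{l+1}$. By (3), the top term of $P$ contributes a unit multiple of $3^{l-1}h^\lambda(1-\frac65z)$. This has degree $3\lambda+1$.

Consider any other term, of exponent $\mu<\lambda$, and let $i$ be least with $\mu\le\kappa_i$. Its coefficient is divisible by $3^i$, so its contribution has degree at most $3\mu+l-i$. Since $\lambda-\mu\ge\max(1,l-i-2)$, this is at most $3\lambda$. ∎

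Put $g_0=0$ and $g_i=3^{i-1}$ for $i\geq 1$. For an $l$-solution $P$ of even type $K$, so that $m=-6K$, formula (3) also gives
$$\deg\big(c^{2K}\theta P\bmod3^{i+1}\big)\le3K+g_i\qquad(i<l).\tag{4}$$

### 3.4. Construction of solutions

By (R4), $N_0\cong\mathbb Z_3$. A generator of $\operatorname{Hom}(N_0,\mathbb Z_3)$ is given by a series $\mathfrak E=\sum_{\lambda\ge0}e_\lambda J^\lambda$. It satisfies $e_\lambda\to0$, $\mathfrak E\not\equiv0\pmod 3$, and $\Phi(\mathfrak E)=0$ for $m=0$. All our solutions will be built from this series.

**Lemma 3.4.** For every $l$, $\mathfrak E\bmod3^l$ is an $l$-solution of type $0$.

*Proof.* We have $\delta(\lambda)\ge\lambda+1$ for $\lambda>0$, so only $0$ is alive. Since $\Phi(1)\equiv0\pmod9$, it follows that $\mathfrak E$ is a constant unit modulo 9.

Assume the claim for some $l\ge2$. Write $\mathfrak E=P+3^lf$, with $P$ the truncation. By Lemma 3.3, $\Phi(f)\equiv-\operatorname{ob}(P)$ has degree $3^{l-2}+1=\delta(3^{l-2})$. So the expansion of $f\bmod 3$ involves $f_{3^{l-2}}$, and involves no $f_\lambda$ with $\delta(\lambda)>3^{l-2}+1$. Its $J$-degree is therefore $3^{l-2}=\kappa_l$. ∎

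**Lemma 3.5.** Let $K\ne0$ be even and $m=-6K$. There is a $\rho(-K)$-solution of type $K$.

*Proof.* Let $N=v(K)$ and $F=\theta\mathfrak E$. Then $c^{-m/3}\theta J^K\mathfrak E=h^KF$. Twice its even part is
$$\omega(h^K)(F+\omega F)+h^K\Big(1-\big(1-\tfrac2{z+1}\big)^K\Big)F.$$
The first summand has degree at most $3K=d$.

In the second summand, a term $\binom Kt(z+1)^{-t}F$ with $t\ge1$ has positive degree only through the terms of $F$ of degree greater than $t\ge3^{v(t)}$. By (4), those terms are divisible by $3^{v(t)+2}$. Also $v\binom Kt\ge N-v(t)$. Hence $J^K\mathfrak E$ truncates to an $(N+2)$-solution $P$. This finishes the proof unless $K/3^N\equiv1\pmod3$, which we now assume.

By Lemma 3.3, $\operatorname{ob}(P)$ has degree $d+3^N+1$. Through (1) it defines a functional on $\mathcal E_1^{2,0}(E_{4m}/3)$. This functional kills boundaries, since it is obtained by dividing an integral functional that factors through $\operatorname{Tr}$. By its degree, it also kills all multiples of $v_1^{2y}$ with $y>3^N$.

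We claim that it kills all cycles. A basis element in (R2b) has the form $v_1^{2y}\overline b_t$, with $t+y=-3K$ and $y$ odd. Suppose $y\le3^N$. Then $v(y)=v(t)\le N$, and there are three possibilities.

- $t=3^{n+1}(6\mu+1)$ and $y=3^{n+1}$. Then $v(3K)=n+1\le N$, which is false.
- $t=3^n(18\mu+11)$ and $y=5\cdot3^n$. Then $v(3K)=n\le N$, which is false.
- $t=3^n(18\mu+11)$ and $y=3^n$. Then $K=-3^n(6\mu+4)$, contrary to our assumption.

This proves the claim. So the functional factors through $\operatorname{Tr}$ modulo 3, and $\operatorname{ob}(P)=\Phi(f)$ for some $f$.

We may take $f$ to be a combination of the $f_\lambda$ with $3K<\delta(\lambda)\le3K+3^N+1$, and then $f_{K+3^N}$ occurs. Every such $\lambda$ is at most $K+3^N$. This is immediate if $\lambda$ is even or $v(\lambda)\le N$. Otherwise $\delta(\lambda)-1$ would be an odd multiple of $3^{N+1}$ in $[3K,3K+3^N]$, and there is none. Thus $P-3^{N+2}f$ is an $(N+3)$-solution. ∎

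**Lemma 3.6.** Let $\kappa$ be odd and alive, and put $\rho=\rho(-\kappa)$. There is a $\min(\rho,r)$-solution of type $\kappa$. If $\rho>r$ and $d\ge3\kappa-1$, it can be chosen to lift to a zero of $\Phi$ modulo $3^{r+1}$.

*Proof.* For $\rho=1$, use $f_\kappa$. Otherwise $\kappa=K+3^n$, with $K$ even and $v(K)>n$.

Put $m'=-m-6K$, so that $d=3K+\lceil m'/2\rceil$. Being alive means
$$3K+3^n+1\le d\le3K+3^{n+1}.$$
Hence $0<m'\le2\cdot3^{n+1}$, and so $v(m')=v(m)=r-1$.

Lemma 3.5 gives a $(\rho+n+2)$-solution $P$ of type $K$ for the parameter $-6K$. If $K=0$, use instead a long enough truncation of $\mathfrak E$. Put $F=c^{2K}\theta P$. Then
$$c^{-m/3}\theta P=F+(c^{m'/3}-1)F.$$
Modulo $3^{\rho+n+2}$, the even part of $F$ has degree at most $3K\le d$.

For $t\geq1$, the coefficient of $z^t$ in $c^{m'/3}$ has valuation at least $v(m')-1-v(t)+2t\ge r-1+t$. By (4), the second summand is therefore a sum of terms divisible by $3^{r-1+t+i}$ and of degree at most $3K+g_i+t$, with $t\ge1$ and $i\ge0$.

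Modulo $3^{n+2+r}$, only the terms with $t+i\le n+2$ matter. These have degree at most $3K+3^n+1\le d$. Thus, for the parameter $m$,
$$\Phi(P)\equiv0\pmod{3^{n+2+\min(\rho,r)}}.$$
Discard the terms $J^\lambda$ with $3\lambda<d$. These include all terms that are nonzero modulo $3^{n+2}$. Dividing the rest by $3^{n+2}$ gives the required solution.

If $\rho>r$, the same estimate with $t+i\le n+3$ shows that the error at the next power of 3 has degree at most $3\kappa+1=\delta(\kappa^+)$. When $d\ge3\kappa-1$, this is the only even degree above $d$ that can occur. A multiple of $3^rf_{\kappa^+}$ removes the error. ∎

### 3.5. Proof of Proposition 3.1

Let $T=N_m^\vee$. For each alive $\kappa$, put $l_\kappa=\min(\rho(-\kappa),r)$. Choose an $l_\kappa$-solution $P_\kappa$ as above, and set $x_\kappa=P_\kappa/3^{l_\kappa}\in T$.

The elements $3^{l_\kappa-1}x_\kappa$ have distinct $J$-degrees, so they form a basis of $T[3]$. Hence the $x_\kappa$ generate a subgroup $T'\cong Y_m$ containing $T[3]$.

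**Claim.** Suppose that $\sum n_\kappa x_\kappa\in3T$, and that $3\mid n_\kappa$ whenever $\rho(-\kappa)>r$. Then $3\mid n_\kappa$ for all $\kappa$.

To see this, drop the terms with $3\mid n_\kappa$. By (2), $\sum n_\kappa\operatorname{ob}(P_\kappa)$ lies in the image of $\Phi$ modulo 3. By Lemma 3.3, its summands have degrees $\gamma(\lambda)$, where $\lambda$ runs over the last terms of distinct chains. These degrees are distinct and are not values of $\delta$. So the sum is empty, which proves the claim.

Suppose $x\in T[3^r]$ and $3x=\sum n_\kappa x_\kappa$. Then $3\mid n_\kappa$ whenever $l_\kappa=r$. The claim gives $3x\in3T'$, and hence $x\in T'$. Therefore $T[3^r]=T'$, which proves (1).

For (2), let $\kappa=-k$. This is the least exponent in $V$, so $\varphi=\pm J^\kappa/3=\pm3^{l_\kappa-1}x_\kappa$. The dual basis gives the stated decomposition.

Next, $\varphi$ kills $N_m[3^r]$ exactly when $\varphi\in3^rT$. If $\rho(k)>r$, then $x_\kappa\in3T$ by Lemmas 3.5 and 3.6, so $\varphi\in3^rT$. Conversely, suppose $\varphi=3^rx$ and write $3x=\sum n_\lambda x_\lambda$. Then $l_\kappa=r$ and $3\nmid n_\kappa$, while $3\mid n_\lambda$ for every other $\lambda$ with $l_\lambda=r$. The claim forces $\rho(k)>r$.

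For (3), we have $d=r=2$, only $\kappa=1$ is alive, and $\rho(-1)=\infty$. Lemma 3.6 gives an element of order 27 in $T$. ∎

## 4. Proof of Theorem A

### 4.1. Inverting $\beta$

Reduction modulo 3 is injective on $H^{>0}(G_{24},E_*)$. By (R2a), the integral $d_3$ therefore vanishes on $\mathcal E^{0,q}$ for $q\ge3$.

It follows from (R1) that inverting $\beta$ in $H^s(\Gamma,E_*)$ is surjective for $s=3$ and bijective for $s\ge4$. The localization is an extension of two copies of $\mathbb F_3[\Delta^{\pm1},\beta^{\pm1}]\otimes\Lambda(\alpha)$, generated by $1$ and $e$.

For $G$, inverting $\beta$ is consequently surjective for $s=4$ and bijective for $s\ge5$. The same ranges hold modulo 3. The centre acts trivially on the localized groups, so $\beta^{-1}H^*(G,E_*)=\widehat H$. This proves (4).

Our normalization is $\beta\Delta=\partial_1x$, where $x$ is a horizontal lift of $\Delta\tilde\alpha$. By (R3), the reductions of $\beta$ and $\Delta$ are horizontal. So is that of $e$.

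### 4.2. Degrees one and two

Let $m\neq0$. The cohomology of $1+3\mathbb Z_3$ with coefficients in $E_{4m}$ is $E_{4m}/3^r$, concentrated in degree one. Thus
$$\partial_r:H^{s-1}(\Gamma,E_{4m}/3^r)\xrightarrow{\ \cong\ }H^s(G,E_{4m})\cong H^{s-1}(\Gamma,E_{4m})/3^r\oplus H^s(\Gamma,E_{4m})[3^r].\tag{5}$$
The second isomorphism is the universal coefficient theorem, and the second projection is restriction to $\Gamma$.

The element $v_1^m$ is invariant modulo $3^r$. With (R2c), this gives $H^0=0$ and $H^1=A_m$.

By (R2c), the groups $H^0$ and $H^1$ of $\Gamma$ with coefficients in $(v_1^{-1}E_*/3^r)_{4m}$ are free of rank one over $\mathbb Z/3^r$. Indeed, for $m>0$ the mod 3 generators lift to $v_1^m$ and to the reduction of its $\Gamma$-Bockstein. The case $m<0$ follows by periodicity.

The long exact sequence for inverting $v_1$, together with (R5), now gives an exact sequence
$$0\to B_m\to H^1(\Gamma,E_{4m}/3^r)\to\mathbb Z/3^r.$$
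For $m>0$ the last map is split by that Bockstein. For $m<0$ it is zero, because multiplication by $v_1^{-m}$ lands in $H^1(\Gamma,E_0/3^r)=0$. This proves (1).

### 4.3. The classes $\beta\Delta^k$

**Lemma 4.1.** Let $m=6k+3$. The restriction
$$H^2(G,E_{4m})\to H^2(G_{24},E_{4m})=\mathbb F_3\{\beta\Delta^k\}$$
behaves as follows.

- If $k\not\equiv5\pmod6$, it is nonzero on an element of order 3.
- If $k\equiv5,11\pmod{18}$, it is nonzero, but vanishes on elements of order 3.
- If $k\equiv17\pmod{18}$, it is zero.

In all cases, $\beta\Delta^k$ lifts to $H^2(\Gamma,E_{4m}/3^r)$, and $H^3(\Gamma,E_{4m})/3^r=N_m/3^r$.

*Proof.* The statements about elements of order 3 follow from (R2d) by applying $\partial_1$.

Now let $k=6t-1$, so that $r=2$. The form $c_6$ is $\Gamma$-invariant modulo 9, and $(9,c_6)=(9,v_1^3)$. We have
$$\omega\Delta^{6t}=\Delta^{6t}\big(1-12t/z+O(z^{-2})\big),$$
and $1/z$ is a unit multiple of $a_2^2$ in $E_*$. By (R1), $\Delta^{6t}$ is therefore $\Gamma$-invariant modulo $(9,c_6)$ exactly when $3\mid t$.

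Suppose $3\nmid t$. The element $v_2^{9t}$ is invariant modulo $(9,c_6)$, and two connecting maps take it to $H^2(G,E_{4m})$. The group $H^1(G_{24},E_*)$ vanishes in degrees divisible by 12. So if this class restricted to zero, $v_2^{9t}$ would lift to $E_{144t}^{G_{24}}$. It would then be a unit multiple of $\Delta^{6t}$ modulo $(9,c_6)$, a contradiction.

Suppose $3\mid t$. The summand $A_m$ restricts to zero already on $\Gamma$. A generator $x(s)/9v_1^i$ of order 9 in $B_m$ has $v(s)\ge2$ and $i\equiv3\pmod{36}$. If $v(s)=2$, then $i=3$ and $s=9t$, which is impossible. So $v(s)\ge3$, and $\mathsf a(v(s)-1)\equiv11$ or $35\pmod{36}$. Thus $i+3\le \mathsf a(v(s)-1)$, and the generator is $c_6$ times an invariant of order 9. Its image restricts to zero, because $c_6\beta=0$ on $G_{24}$.

It remains to lift $\beta\Delta^k$ when $k\equiv-1\pmod{18}$. By Proposition 3.1(3),
$$d_3(\beta\Delta^{-1})\in N_{-3}[3]\subset9N_{-3}.$$
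So $\beta\Delta^{-1}$ lifts to $H^2(\Gamma,E_{-12}/9)$. Since $H^2(\Gamma,E_0/9)=0$, this lift is the boundary of some $y\in H^1(\Gamma,E_0/(9,c_6))$. The boundary of $\Delta^{k+1}y$ then lifts $\beta\Delta^k$.

Finally, $H^3(\Gamma,E_{4m})=N_m/\langle d_3(\beta\Delta^k)\rangle$. The lifting statement says that $d_3(\beta\Delta^k)\in3^rN_m$. ∎

### 4.4. Degrees three and four

The group $H^4(\Gamma,E_{4m})$ is $\mathbb Z/3$ for $m\equiv0,1\pmod6$, and zero otherwise. For $6\mid m$, (R1) gives $H^3(\Gamma,E_{4m})=N_m$. So for $3\mid m$, part (3) follows from (5), Proposition 3.1 and Lemma 4.1. For $3\nmid m$, we have $H^4=H^3(\Gamma,E_{4m}/3)$, and part (3) follows from (R2a).

We next show that $\sum_s(-1)^s\operatorname{rank}H^s(\Gamma,E_{4m})=0$. This sum is the Euler characteristic of the mod 3 reduction of the integral bottom row. That complex injects into the bottom row for $E_{4m}/3$. Likewise, $v_1$ injects the row for $E_{4m-4}/3$ into the row for $E_{4m}/3$.

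Both cokernels are finite. They have equal terms in degrees 0 and 3, and equal terms in degrees 1 and 2. So the Euler characteristic is independent of $m$, and it vanishes by (R4).

Now (5) gives
$$H^1\oplus H^3\oplus H^4(\Gamma,E_{4m})\cong H^2\oplus H^4.$$
Cancellation of finite abelian groups proves (2). ∎

## 5. Proof of Theorem B

Fix $X=X_{a,b}$, and identify its $E_2$-term with $H^*(G,E_*)$ using $\iota$.

### 5.1. The localized spectral sequence

Put $R=\mathbb F_3[\Delta^{\pm3},\beta^{\pm1}]\otimes\Lambda(\zeta,\Delta^2e)$.

**Lemma 5.1.** The $\beta$-inverted spectral sequence of $X$ vanishes at $E_{10}$. The differential $d_5$ is nonzero only for $m\equiv0\pmod 3$, and $d_9$ only for $m\equiv1\pmod3$. The permanent cycles are
$$\widehat Z=R\{1,\alpha,\alpha\Delta\}\cdot\Delta^a(1+b\varepsilon)\iota.$$

*Proof.* The restrictions on $m$ hold because $\widehat H$ vanishes for $m\equiv2\pmod3$.

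First take the sphere. By (R7), $R$ consists of cycles for $d_5$ and $d_9$, and $d_5\Delta=\pm\alpha\beta^2(1+t\varepsilon)$ for some $t\in\mathbb F_3$. Note that $\Delta\varepsilon\in R$. It follows that $E_6=R\{1,\alpha\Delta^2\}$. Restriction to $G_{24}$ gives $d_9(\alpha\Delta^2)=\pm\beta^5$.

In $E_6$ we have $\alpha=-t\varepsilon\alpha=-t(\Delta\varepsilon)\Delta^{-3}\cdot\alpha\Delta^2$. Since $\alpha$ is a permanent cycle, $t=0$. This proves the lemma for the sphere.

We have $d_5\varepsilon=-\varepsilon\nu$. Hence $\Delta^a(1+b\varepsilon)\iota$ is a $d_5$-cycle for $X$, and it is a $d_9$-cycle by degree. It freely generates the localized spectral sequence of $X$ over that of the sphere. ∎

Write $D^{s,m}$ for $\widehat H/\widehat Z$ in bidegree $(s,4m)$. Let $I^{s,m}\subset\widehat H$ be the image of $H^s(G,E_{4m})$.

Localization is bijective for $s\ge5$ and surjective for $s=4$. So the spectral sequence of $X$ vanishes at $E_{10}$ in filtrations $\ge13$. A class $x$ is a permanent cycle exactly when its localization $\hat x$ lies in $\widehat Z$. A permanent cycle of filtration $\ge5$ is a boundary exactly when its localized source can be chosen in $I$.

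For $n=4m-s$ with $1\le s\le4$, this gives an exact sequence
$$0\to F_n\to\pi_nX\to Z_n\to0,\qquad Z_n=\ker\big(H^s(G,E_{4m})\to D^{s,m}\big),\tag{6}$$
apart from an additional free summand $\mathbb Z_3$ when $n=0$. The group $F_n$ lies in a single filtration, and
$$F_n\cong\begin{cases}D^{s-1,m}/\operatorname{im}I^{s-1,m},&m\not\equiv2\pmod3,\\ D^{s-5,m-1},&m\equiv2\pmod3.\end{cases}\tag{7}$$

### 5.2. The image in low filtration

Put $\sigma=\beta^{-1}\tilde\alpha$, so that $\partial_1\sigma=1$. The localized spectral sequence of $X/3$ is $\widehat H\oplus\sigma\widehat H$, with $\sigma$ a permanent cycle. Its horizontal part is $\mathbb F_3[\Delta^{\pm1},\beta^{\pm1}]\otimes\Lambda(\alpha',e,\sigma)$.

By (R2b), $H^2(\Gamma,E_{16}/3)$ injects into the cohomology of $G_{24}$. Hence (R2d) and (R3) give
$$v_1=\pm\sigma\alpha,\qquad\alpha'=\alpha\pm\sigma\alpha\zeta.\tag{8}$$

Let $L^s$ be the localized image of $H^s(\Gamma,E_*/3)$. The image of $H^s(G,E_*/3)$ is then $L^s\oplus\zeta L^{s-1}$.

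**Lemma 5.2.**

- $L^0$ is spanned by $1$ and $v_1$.
- $L^1$ is spanned by $\alpha'\Delta^k$ for $k\in\mathcal K$ and $\sigma\beta\Delta^k$ for $k\not\equiv5\pmod6$.
- $L^2$ is zero for $m=6k+1$, and is spanned by $\beta\Delta^k$ for $m=6k+3$. For $m=6k+4$ it is spanned by $\sigma\alpha\beta\Delta^k$ and, if $k\equiv3\pmod6$, by $\alpha'e\beta^{-1}\Delta^{k+1}$ as well.
- $L^3$ contains all horizontal classes of degree 3.

*Proof.* This follows from (R2c–e) and §4.1, except for one ambiguity. A lift of $\Delta^k\tilde\alpha$ localizes to $\sigma\beta\Delta^k+te\beta^{-1}\Delta^{k+1}$ for some $t\in\mathbb F_3$.

Reduce modulo $v_1$. By (R6) and degree considerations, $\Delta$ becomes $\pm w^3$. Both the lift and $\tilde\alpha\Delta^k$ become multiples of $w^{3k+1}\alpha$. They agree on $G_{24}$, so they are equal. Thus $te\beta^{-1}\Delta^{k+1}$ is divisible by $v_1$, and (8) forces $t=0$. ∎

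The next table lists all nonzero groups $\widehat H^s$ with $0\le s\le4$. Each listed class is to be multiplied by $\Delta^k$. Where a condition in the last column fails, $I=0$ unless stated otherwise.

| $m$ | $s$ | basis | $\dim D$ for $j=0,1,2$ | $I$ |
|---|---|---|---|---|
| $6k$ | 0 | $1,\ \varepsilon$ | 1, 1, 2 | $\langle1\rangle$ if $k=0$ |
| | 1 | $\zeta$ | 0, 1, 1 | all if $k=0$ |
| | 3 | $e$ | 1, 1, 0 | all if $k=0$ or $\rho(k)\le r$ |
| | 4 | $\beta^2\Delta^{-1},\ \varepsilon\beta^2\Delta^{-1}$ | 2, 1, 1 | all |
| $6k+1$ | 0 | $\alpha e\beta^{-2}\Delta$ | 1, 0, 0 | 0 |
| | 1 | $\alpha,\ \varepsilon\alpha$ | 1, 0, 1 | $\langle\alpha\rangle$ if $k=0$ |
| | 2 | $\alpha\zeta$ | 0, 0, 1 | all if $k\in\mathcal K$ |
| | 4 | $\alpha e$ | 0, 1, 0 | all |
| $6k+3$ | 1 | $e\beta^{-1}\Delta$ | 1, 0, 1 | 0 |
| | 2 | $\beta,\ \varepsilon\beta$ | 1, 1, 2 | $\langle\beta\rangle$ if $k\not\equiv17\ (18)$ |
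| | 3 | $\beta\zeta$ | 0, 1, 1 | all |
| $6k+4$ | 0 | $\alpha\zeta\beta^{-1}\Delta$ | 0, 1, 0 | 0 |
| | 2 | $\alpha e\beta^{-1}\Delta$ | 1, 0, 0 | 0 |
| | 3 | $\alpha\beta,\ \varepsilon\alpha\beta$ | 1, 0, 1 | all if $k\equiv3\ (6)$, else $\langle\alpha\beta\rangle$ |
| | 4 | $\alpha\beta\zeta$ | 0, 0, 1 | all |

The fourth column is read from Lemma 5.1. In the two-dimensional groups the permanent cycles are as follows, and the same holds after multiplying by powers of $\beta$.

- In $\langle1,\varepsilon\rangle\Delta^k$ they are $\langle1+b\varepsilon\rangle\Delta^k$, $\langle\varepsilon\rangle\Delta^k$ and $0$, for $j=0,1,2$ respectively.
- In $\langle1,\varepsilon\rangle\alpha\Delta^k$ they are $\langle1+b\varepsilon\rangle\alpha\Delta^k$, everything, and $\langle\varepsilon\rangle\alpha\Delta^k$.

Multiplication by $\beta^{-2}\Delta$ shows that $\dim D^{s-4,m}$ at $j$ equals $\dim D^{s,m}$ at $j+1$. This evaluates the second case of (7).

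We now justify the last column.

- For $m=0$, use (R4). For $s=4$, use §4.1.
- For $3\nmid m$, (5) gives $I^{s,m}=\partial_1L^{s-1}$. The map $\partial_1$ extracts the coefficient of $\sigma$, so Lemma 5.2 and (8) give the entries.
- For $3\mid m$ and $s\le2$, use the inclusion $I^{s,m}\subset L^s\oplus\zeta L^{s-1}$ together with Lemma 4.1.
- For $m=6k$ and $s=3$, the class $e\Delta^k$ is detected on $\Gamma$. Use (5) and Proposition 3.1(2).
- For $m=6k+3$ and $s=3$, take the lift of $\beta\Delta^k$ from Lemma 4.1. By (R3), its image under $\partial_r$ localizes to $\pm\zeta\beta\Delta^k$.

### 5.3. The groups $Z_n$

For $3\nmid m$ the cohomology is elementary abelian, so the table determines $Z_n$. For $m=0$ it is determined by the table and (R4).

For the other $m$ we use an elementary fact. Let $H\to\mathbb F_3$ be a nonzero map from a finite abelian 3-group. An element of least order outside the kernel generates a summand, which has a complement inside the kernel. Passing to the kernel therefore divides the order of that summand by 3.

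The least orders of elements with nonzero localization are as follows.

- For $m=6k$ and $s=3$, when $\rho(k)\le r$, the order is $3^{\rho(k)}$. This follows from (5) and Proposition 3.1.
- For $m=6k+3$ and $s=2$, it is 3 if $k\not\equiv5\pmod6$, and 9 if $k\equiv5,11\pmod{18}$. This is Lemma 4.1.
- For $m=6k+3$ and $s=3$, it is 3 if $k\not\equiv5\pmod6$, and 9 otherwise. Indeed, the elements of order 3 have image $\partial_1(L^2\oplus\zeta L^1)$, and $r=2$ when $k\equiv5\pmod 6$.

There remains the case $m=6k\ne0$, $s=4$. Here
$$H^4=\langle\partial_rg\rangle\oplus\partial_rN'\oplus\langle x_0\rangle,$$
where $x_0$ is $\partial_1$ of a horizontal class localizing to $\sigma\beta^2\Delta^{k-1}$. By (R3), $\partial_rg$ localizes to $\pm\varepsilon\beta^2\Delta^{k-1}$ and $\partial_rN'$ localizes to zero. The class $x_0$ localizes to $\beta^2\Delta^{k-1}$. Thus $Z_{24k-4}$ is the sum of $\partial_rN'$ and
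$$\begin{cases}\langle3\partial_rg\rangle,&j=0,\\ \langle3\partial_rg\rangle\oplus\langle x_0\rangle,&j=1,\ b=0,\\ \langle\partial_rg\pm x_0\rangle,&j=1,\ b\ne0,\\ \langle\partial_rg\rangle,&j=2.\end{cases}\tag{9}$$

### 5.4. The extensions

Since $3F_n=0$, the extension (6) is determined by the map $u:Z_n[3]\to F_n$ that lifts an element to $\pi_nX$ and multiplies it by 3.

**Lemma 5.3.** If $m\equiv2\pmod3$, then $u=0$. Otherwise, write $x\in Z_n[3]$ as $\partial_1\tilde x$, and let $\tilde x$ localize to $y+\sigma\hat x$. Then $u(x)=\pm[y]$ under (7).

*Proof.* Let $T_m$ be the filtration of $X$ obtained by décalage of the Adams–Novikov tower, so that $\pi_n(T_m/T_{m+1})=H^{4m-n}(G,E_{4m})$. Since $E_*$ is even and torsion free, $T_m/3$ is the corresponding filtration of $X/3$.

Lift $x$ to $\xi\in\pi_nT_m$, and lift $3\xi$ to $\xi'\in\pi_nT_{m+1}$. Apply the usual $3\times3$ argument [May, Lemma 4.6] to multiplication by 3 on $T_{m+1}\to T_m\to T_m/T_{m+1}$. It gives a choice of $\tilde x$ whose boundary in $\pi_n(T_{m+1}/3)$ is the reduction of $\pm\xi'$.

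So the class detecting $3\xi$ reduces, up to sign, to the differential of $\tilde x$. Since $\sigma\hat x$ is a permanent cycle, this is the differential of $y$. It vanishes if $m\equiv2\pmod 3$, where the localized groups are zero. Reduction is injective in filtrations $\ge5$, and changing $\tilde x$ changes $y$ by an element of $I^{s-1,m}$. The lemma follows. ∎

The localization of $\tilde x$ lies in $L^{s-1}\oplus\zeta L^{s-2}$. We examine each $s$ using Lemma 5.2 and (8).

**Case $s=1$.** The only classes are $1\in I$ and $v_1=\pm\sigma\alpha$. So $u=0$.

**Case $s=2$.** The only class that can have $y\notin I$ is
$$\alpha'\Delta^k=\alpha\Delta^k\pm\sigma\alpha\zeta\Delta^k,\qquad 0\ne k\in\mathcal K.$$
We need $\alpha\zeta\Delta^k\in\widehat Z$ and $\alpha\Delta^k\notin\widehat Z$. This happens exactly in column II. The group $Z_n$ is elementary abelian, so the extension replaces one $\mathbb Z/3$ by $\mathbb Z/9$.

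**Case $s=3$.** For $m=6k$ we have $F_n=0$. For $m=6k+1$ we have $y\in I$.

For $m=6k+3$, the class $y$ ranges over $\langle\beta\Delta^k\rangle$. This is nonzero in $F_n$ exactly when $k\equiv17\pmod{18}$ and we are outside column I. In that case $r=2$. Write $H^3=\langle\partial_2y_0\rangle\oplus H'$, where $y_0$ lifts $\beta\Delta^k$ and $H'$ localizes to zero.

For any mod 9 class $y'$ we have $3\partial_2y'=\partial_1(y'\bmod3)$. Hence $u(3\partial_2y_0)=\pm[\beta\Delta^k]$ and $u(3H')=0$. After adding multiples of $3\partial_2y_0$ to the generators of order 3 of $H'$, we have $u(H'[3])=0$. So the extension triples the order of the cyclic summand $Z_n\cap\langle\partial_2y_0\rangle$. The result is $\mathbb Z/27$ in column II, and $\mathbb Z/9$ in columns III and IV.

For $m=6k+4$, only
$$\alpha'e\beta^{-1}\Delta^{k+1}=\alpha e\beta^{-1}\Delta^{k+1}\pm\sigma\varepsilon\alpha\beta\Delta^k,\qquad k\equiv3\pmod6,$$
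has $y\ne0$. We may add to it any multiple of $\sigma\alpha\beta\Delta^k$. For $F_n\ne0$ we need $j=0$. A permanent cycle with nonzero $\varepsilon$-coefficient then exists exactly when $b\ne0$. So in column II one $\mathbb Z/3$ becomes $\mathbb Z/9$.

**Case $s=4$.** For $m\not\equiv2\pmod 3$, the group $F_n$ is nonzero in only two situations.

The first is $m=6k+4$ with $k\not\equiv3\pmod6$, in column I. There $L^3\oplus\zeta L^2=\langle\alpha\beta,\sigma\alpha\beta\zeta\rangle\Delta^k$. So $y\in I$ and $u=0$.

The second is $m=6k\neq 0$ with $\rho(k)>r$ and $j\ne2$. For $f\in N_m$ we have $3^{r-1}\partial_rf=\partial_1(f\bmod3)$, and hence
$$u(3^{r-1}\partial_rf)=\pm\varphi(f)\,[e\Delta^k].$$
Also $u(x_0)=0$ whenever $x_0\in Z_n$. Adjust the generators of $N'$ of order less than $3^r$ by multiples of $3g$, so that $u$ vanishes on $(\partial_rN')[3]$. The extension then triples the order of the cyclic summand involving $g$ in (9). Together with the case $\rho(k)\le r$, this gives the entries ↓ and ↑ in the row $i=-4$.

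All groups and extensions in (6) are now determined. Substituting Theorem A, (R4), the table of §5.2 and the kernels of §5.3 into (6) and (7) gives the two tables of Theorem B. The five exceptional stems come from the free summands and from the conditions "$k=0$" in the table of §5.2. ∎
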